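\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\title[Polynomial approximation with asymmetric weights]{A solution of Bernstein's problem for asymmetric monotone weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Bernstein's approximation problem for continuous weights $W$
that decrease on the negative half-line and increase on the positive
one, without any symmetry or convexity assumption. Polynomials are
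dense, in the weighted uniform norm or in a weighted $L^p$ norm,
exactly when all solutions of an explicit recursion built from the
numbers $\log W(\pm4^k)$ grow at most linearly. An equivalent form is
a series test. For weights that are log-convex on each half-line, this
completes the answer to a question of Mergelyan and Ehrenpreis. The
same recursion gives the rate of approximation of the Cauchy kernel,
the closure of the polynomials when they are not dense, and a sharp
two-sided version of Carleman's condition in the moment problem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study weighted polynomial approximation on the real line when the
weight behaves differently at $+\infty$ and at $-\infty$. By a
\emph{weight} we mean a continuous function $W:\R\to[1,\infty)$ with
\begin{equation}\label{eq:growth}
\lim_{|x|\to\infty}\frac{\log W(x)}{\log|x|}=\infty.
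\end{equation}
Let $C_W^0$ be the space of complex functions $f$ with
$f/W\in C_0(\R)$, and let $L_W^p$, $1\leq p<\infty$, be the space of
those with $f/W\in L^p(\R)$. Throughout, $X$ is any one of these
spaces, with the norm
\[
\|f\|_X=\|f/W\|_\infty\qquad\text{or}\qquad\|f\|_X=\|f/W\|_p,
\]
respectively. Bernstein's problem asks whether the polynomials are
dense in $X$. If they are not, one wants to know their closure.

We call $W$ \emph{monotone} if both $W(x)$ and $W(-x)$ are
nondecreasing for $x\geq0$, and \emph{log-convex} if both
$\log W(e^t)$ and $\log W(-e^t)$ are convex in $t$. Neither term
includes evenness.

The general density criteria, such as those of Mergelyan
\cite{Mergelyan1956}, de~Branges \cite{deBranges1959} and Poltoratski
\cite{Poltoratski2011}, lead to an extremal problem for polynomials,
or to a search for an entire function or its zero set. Explicit
results are few; see \cite{Poltoratski2026} for a recent discussion.
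Hall \cite{Hall1939} showed that density requires
\begin{equation}\label{eq:hall}
\int_\R\frac{\log W(x)}{1+x^2}\,dx=\infty.
\end{equation}
For even log-convex weights this is also sufficient, by Izumi and
Kawata \cite{IzumiKawata1937} and Carleson \cite{Carleson1951}.
Borichev \cite{Borichev2000} showed that a monotone weight cannot be
tested through its largest log-convex minorant.

Without symmetry there is a second obstruction, because polynomials
must also be dense on each half-line. After a reflection if necessary,
density therefore requires
\begin{equation}\label{eq:twointegrals}
\int_1^\infty\frac{\log W(x)}{x^2}\,dx=\infty,
\qquad
\int_1^\infty\frac{\log W(-x)}{x^{3/2}}\,dx=\infty.
\end{equation}
The question whether such conditions suffice goes back to Mergelyan
and to Ehrenpreis \cite[Problem~13.8]{Ehrenpreis1970}; we follow the
account in \cite{SSodin2019}. Volberg \cite{Volberg1983} proved that
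they do if $x^{-1}\log W(x)$ and $x^{-1/2}\log W(-x)$ tend to zero
and vary slowly in a strong sense. M.~Sodin \cite{MSodin1996} kept a
hypothesis of this kind on the positive half-line and assumed only a
density property on the negative one. S.~Sodin
\cite[Theorem~2]{SSodin2019} proved sufficiency when $\log W(t^2)$
and $\log W(-e^t)$ are convex for large $t$. However, M.~Sodin
\cite{MSodin1996} also found a log-convex weight that satisfies
\eqref{eq:twointegrals} and for which density fails. Thus there are
further obstructions. To our knowledge, they have not been identified
even for log-convex weights.

For even log-convex weights that violate \eqref{eq:hall}, Borichev
\cite{Borichev2001}, extending work of Koosis \cite{Koosis1964},
identified the closure with the set of entire functions of zero
exponential type in $X$. He asked whether monotonicity can replace
log-convexity, and Alpay and Ivanisvili \cite{AlpayIvanisvili2026}
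recently showed that it cannot. Evenness cannot be dropped either.
If $\log W(x)=x^{3/4}$ and $\log W(-x)=x^{1/4}$ for $x\geq0$, then
$\cosh\sqrt z\in C_W^0$, while limits of polynomials have order at
most $1/4$ by the Phragm\'en--Lindel\"of principle. A description of
the closure must therefore involve a growth scale adapted to $W$.

We answer both questions for all monotone weights. A single scalar
recursion decides density, lists all the obstructions, and supplies
the growth scale of the closure. The density criterion holds under a
hypothesis considerably weaker than monotonicity.

\section{Main results}\label{sec:results}

A weight is \emph{admissible} if, for some $A\geq1$,
\begin{equation}\label{eq:admissible}
\log W(\theta x)\leq A\log W(x),
\qquad x\in\R,\quad \tfrac14\leq\theta\leq1.
\end{equation}
The case $A=1$ is monotonicity. In general, $\log W$ may rise
arbitrarily fast and may fall like a power of $|x|$.

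Put $a_k^\pm=\log W(\pm4^k)$ for $k\geq1$. For $c\geq0$, define
$y_k=y_k(c)$ by $y_0=c$, $y_1=4c$, and
\begin{equation}\label{eq:recursion}
y_{k+1}=\max\bigl\{2y_k-y_{k-1},\ 2y_k-a_k^+,\ 2y_k-a_k^-,\
4y_k-a_k^+-a_k^-\bigr\}.
\end{equation}
The differences $y_{k+1}-y_k$ are nondecreasing. Let
$D(c)\in[0,\infty]$ be their limit, and set
\[
c_*=\sup\{c:D(c)<\infty\},\qquad
c_n=\sup\{c:D(c)\leq n\}\quad(n>0).
\]

Next, let $\Lambda$ be an infinite subset of $\{\pm4^k:k\geq1\}$, and
let $4^{k_1}<4^{k_2}<\cdots$ be the moduli of its points. Put
$\kappa_j=3$ if $\Lambda$ contains both points $\pm4^{k_j}$, and
$\kappa_j=1$ otherwise. For $|\lambda|=4^{k_j}$, define
\begin{equation}\label{eq:omega}
\omega_\Lambda(\lambda)=\prod_{l<j}\frac1{1+\kappa_l(k_{l+1}-k_l)}.
\end{equation}

\begin{theorem}\label{thm:main}
For an admissible weight $W$, the following are equivalent.
\begin{enumerate}
\item[(i)] The polynomials are dense in $X$.
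\item[(ii)] $c_*=\infty$; that is, $y_k(c)=O(k)$ for every $c>0$.
\item[(iii)] For every infinite set $\Lambda\subset\{\pm4^k:k\geq1\}$,
\begin{equation}\label{eq:series}
\sum_{\lambda\in\Lambda}\omega_\Lambda(\lambda)\log W(\lambda)=\infty.
\end{equation}
\end{enumerate}
Moreover, whether or not these conditions hold, for all integers
$n\geq1$,
\begin{equation}\label{eq:rate}
C_1^{-1}e^{-Cc_n}\leq
\inf_{\deg Q<n}\Bigl\|\frac1{x-i}-Q\Bigr\|_X
\leq C_1e^{-c_n/C},
\end{equation}
where $Q$ runs over polynomials, $C$ depends only on $A$, and $C_1$
depends only on $W$ and $X$.
\end{theorem}

If $\Lambda$ contains all the points $\pm4^k$, then
$\omega_\Lambda(\lambda)=4/|\lambda|$, and \eqref{eq:series} is Hall's
condition. If $\Lambda=\{-4^k:k\geq1\}$, then
$\omega_\Lambda(\lambda)=2/\sqrt{|\lambda|}$, and \eqref{eq:series} is
the second condition in \eqref{eq:twointegrals}. The remaining sets
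give the missing obstructions. In particular, density is independent
of $X$, is unaffected by raising $W$ to a positive power, and depends
only on the unordered pairs $\{W(4^k),W(-4^k)\}$. Some hypothesis
like \eqref{eq:admissible} is needed for such a statement, since a
weight with finite logarithmic integral may be arbitrarily large at
the points $\pm4^k$. Two-sided bounds like \eqref{eq:rate} were
obtained for even weights of regular growth by Kononova
\cite{Kononova2020}, completing an upper bound of Mergelyan.

When density fails, the solution with $c=c_*$ describes the closure.
Write $M(r,F)=\max_{|z|\leq r}|F(z)|$.

\begin{theorem}\label{thm:closure}
Let $W$ be a monotone weight with $c_*<\infty$. The closure of the
polynomials in $X$ is the set of entire functions $F\in X$ such that
\begin{equation}\label{eq:closure}
\log^+M(4^k,F)=O\bigl(y_k(c_*)\bigr),\qquad k\to\infty.
\end{equation}
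These functions have zero exponential type. The closure contains every
entire function of zero exponential type in $X$ if and only if
\begin{equation}\label{eq:zerotype}
\lim_{k\to\infty}4^{-k}y_k(c)>0\qquad\text{for every }c>c_*.
\end{equation}
\end{theorem}

The criterion also locates the regularity under which the two
integrals in \eqref{eq:twointegrals} suffice.

\begin{corollary}\label{cor:half}
Let $W$ be a weight satisfying \eqref{eq:twointegrals}, with
$\log W(-e^t)$ convex for large $t$. If $x^{-1/2}\log W(x)$ is
nondecreasing for large $x$, then the polynomials are dense in $X$.
The exponent $1/2$ cannot be replaced by any smaller number, even for
log-convex weights.
\end{corollary}

For finite continuous weights, this contains the theorems of Volberg
and S.~Sodin. It does not contain M.~Sodin's theorem, which allows an
irregular weight on one half-line.

Recall that a positive measure on $\R$ with finite moments is
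\emph{determinate} if no other positive measure on $\R$ has the same
moments. Part (b) below is a two-sided form of Carleman's condition.

\begin{corollary}\label{cor:moments}
\textup{(a)} For an admissible weight $W$, the measure $dx/W(x)$ is
determinate if and only if $c_*=\infty$.

\textup{(b)} Let $M_n^\pm>0$ satisfy $M_0^\pm=1$ and
$(M_n^\pm)^{1/n}\to\infty$, and put $W(\pm x)=\sup_{n\geq0}x^n/M_n^\pm$
for $x\geq0$. Then $c_*=\infty$ if and only if every positive measure
$\mu$ with
\[
\int_{[0,\infty)}x^n\,d\mu\leq M_n^+,\qquad
\int_{(-\infty,0)}|x|^n\,d\mu\leq M_n^-\qquad(n\geq0)
\]
is determinate.
\end{corollary}

As in Mergelyan's approach \cite{Mergelyan1956}, we estimate the
polynomials dominated by $W$. In degree $n$ they are governed by an
equilibrium potential $u_n$, and the main task is to prove that
$u_n(i4^k)$ is comparable to $y_k(c_n)$, uniformly in $n$ and $k$.
Over a range of scales, $u_n$ can grow like $\log r$, $\sqrt r$, or
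$r$, according as it touches $\log W$ on neither half-line, on one, or
on both. These are the alternatives in \eqref{eq:recursion}. The
picture was suggested by the alternation of gaps and Chebyshev factors
in \cite{AlpayIvanisvili2026}; for earlier uses of harmonic measure in
slit domains in this problem, see \cite{Volberg1983,BorichevSodin2001}.
Each change of regime costs a constant factor, and the number of
changes is unbounded. We show that these losses do not accumulate,
because each return to a faster regime produces a gain that
outweighs them.

\section{Proofs of the main results}\label{sec:proof}

Until the end of the proof of Theorem~\ref{thm:closure}, $W$ is
admissible and $\varphi=\log W$. Multiply $\varphi$ by an even
continuous function that vanishes on $[0,2]$, increases on $[2,4]$,
and equals one on $[4,\infty)$. This gives an equivalent norm and
changes neither $A$ nor the numbers $a_k^\pm$. We therefore assume
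that $\varphi=0$ on $[-2,2]$. Put $a_k^\pm=0$ and $y_k=4^kc$ for
$k\leq0$.

We call $+$ and $-$ the two \emph{sides}. For a nonempty set $\sigma$
of sides, let $a_k^\sigma=\sum_{s\in\sigma}a_k^s$ and
$q_\sigma=2^{|\sigma|}$. In terms of $d_k=y_{k+1}-y_k$, the recursion
reads
\begin{equation}\label{eq:increments}
d_k=\max\Bigl\{d_{k-1},\
\max_{\sigma\neq\emptyset}\bigl((q_\sigma-1)y_k-a_k^\sigma\bigr)\Bigr\},
\qquad k\in\Z.
\end{equation}
By \eqref{eq:admissible}, for each side $s$,
\begin{equation}\label{eq:sampling}
a_k^s\leq Aa_{k+1}^s,\qquad
a_k^s/A\leq\varphi(sr)\leq Aa_{k+1}^s\quad(4^k\leq r\leq4^{k+1}).
\end{equation}

\begin{lemma}[The recursion]\label{lem:recursion}
We have $y_{k+1}\leq4y_k$, and $y_k(c)$ is nondecreasing and convex in
each of $k$ and $c$, and continuous in $c$. For $n>0$ we have $c_n>0$
and $D(c_n)=n$; every $c>0$ with $D(c)<\infty$ is of this form, and
$c_n\uparrow c_*$ as $n\to\infty$. If $c_*<\infty$, then, as
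$k\to\infty$,
\begin{equation}\label{eq:critical}
\frac{y_k(c_*)}k\to\infty,\qquad
\frac{y_k(c)}{y_k(c_*)}\to\infty\quad(c>c_*),\qquad
\frac{y_k(c_*)}{4^k}\to0.
\end{equation}
\end{lemma}

\begin{proof}
The first sentence follows by induction from \eqref{eq:recursion} and
\eqref{eq:increments}, which also show that each $d_k$ is continuous,
nondecreasing and convex in $c$. Thus $D=\sup_kd_k$ is convex and
lower semicontinuous, with $D(0)=0$ and $D(c)\geq3c$.

Suppose that $D(c)<\infty$, and put $d=D(c)+1$. By \eqref{eq:growth},
there is $k_0\geq1$ such that $a_k^\pm\geq3(c+1+kd)$ for $k>k_0$.
Choose $c'\in(c,c+1)$ with $d_{k_0}(c')\leq d$. Induction in
\eqref{eq:increments} gives $d_k(c')=d_{k_0}(c')$ for $k>k_0$, so
$D(c')<\infty$. Hence $c_*>0$, and $D(c_*)=\infty$ if $c_*<\infty$.
It follows that $D$ is a continuous increasing bijection from
$[0,c_*)$ onto $[0,\infty)$. This proves the statements about $c_n$
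and the first limit in \eqref{eq:critical}.

For $0\leq c'<c_*<c$, convexity gives
\[
y_k(c_*)\leq y_k(c')+\frac{c_*-c'}{c-c'}\,y_k(c),
\]
and $y_k(c')=O(k)=o(y_k(c))$. Divide by $y_k(c)$, let $k\to\infty$,
and then let $c'\uparrow c_*$. This proves the second limit. The third
follows because $y_k(c)\leq4^kc$.
\end{proof}

We now introduce versions of sub- and supersolutions of
\eqref{eq:recursion} that tolerate a constant $B\geq1$. A nonnegative,
nondecreasing, convex sequence $(b_k)_{k\in\Z}$ is a \emph{lower
sequence} if, for all $j\leq k$ and all $\sigma\neq\emptyset$,
\begin{equation}\label{eq:lower}
b_j\leq B\Bigl(q_\sigma^{j-k}b_k+
\sum_{j\leq l<k}q_\sigma^{j-l}a_l^\sigma\Bigr).
\end{equation}
Let $(m_k)_{k\in\Z}$ satisfy $0<m_k\leq m_{k+1}\leq Bm_k$. A side $s$
is \emph{free} at $l$ if $a_l^s>Bm_l$. We call $m$ an \emph{upper
sequence} if the following two statements hold for all $j<k$. First,
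if both sides are free at every $l\in[j,k)$, then $m$ is affine on
$[j,k]$. Second, if $\sigma\neq\emptyset$ and each side outside
$\sigma$ is free at every $l\in[j,k)$, then
\begin{equation}\label{eq:upper}
q_\sigma^{j-k}m_k+\sum_{j\leq l<k}q_\sigma^{j-l}\min(a_l^\sigma,m_l)
\leq Bm_j.
\end{equation}
Both notions are preserved when $B$ is increased.

\begin{lemma}[Comparison]\label{lem:comparison}
If $b$ is a lower sequence and $m$ is an upper sequence, then
\[
\sup_{k\geq0}\frac{b_k}{m_k}\leq
C\Bigl(1+\limsup_{k\to\infty}\frac{b_k}{m_k}\Bigr),
\]
where $C$ depends only on $A$ and $B$.
\end{lemma}

\begin{proof}
Put $\rho_k=b_k/m_k$. We may assume that
$\rho_\infty=\limsup\rho_k$ is finite, so that
$R=\sup_{k\geq0}\rho_k$ is finite too. Let $L\geq1$ be an integer, to
be fixed at the end. In this proof, constants $C$ depend only on $A$
and $B$, whereas constants $K$ may also depend on $L$.

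Let $\sigma_k$ be the set of sides that fail to be free at some index
in $[k,k+2L]$. It contains both sides when $k\leq0$. If $s$ is not
free at $l'\in[k,k+2L]$, then \eqref{eq:sampling} gives
\begin{equation}\label{eq:lookahead}
a_l^s\leq A^{2L}Bm_{l'}\leq Km_k\qquad(k\leq l\leq l').
\end{equation}

We first show that, for $0\leq j<k$,
\begin{equation}\label{eq:stretch}
\rho_j\leq C\rho_k+K\qquad\text{if $\sigma_l$ is constant on }[j,k).
\end{equation}
Suppose that the constant value $\sigma$ is nonempty. By
\eqref{eq:lookahead}, $a_l^\sigma\leq K\min(a_l^\sigma,m_l)$ on
$[j,k)$, and the sides outside $\sigma$ are free there. Hence
\eqref{eq:lower} and \eqref{eq:upper} give
$b_j\leq B^2(\rho_k+K)m_j$.

Suppose instead that the constant value is empty. Let $j_0\leq j$ be
the least index with $\sigma_l=\emptyset$ on $[j_0,k)$, and take
$s\in\sigma_{j_0-1}$. Let $N$ be the least integer with
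$2^N\geq2B$. By \eqref{eq:lower} for $\{s\}$, \eqref{eq:sampling} and
\eqref{eq:lookahead},
\[
b_{j_0-N}\leq\tfrac12b_{j_0}+Km_{j_0}.
\]
Thus either $\rho_{j_0}\leq4K$, or $b_{j_0-N}\leq\frac34b_{j_0}$. In
the second case, since $b$ is convex and $m$ is affine on $[j_0,k]$,
\[
b_k\geq\Bigl(1+\frac{k-j_0}{4N}\Bigr)b_{j_0},\qquad
m_k\leq\bigl(1+B(k-j_0)\bigr)m_{j_0},
\]
so $\rho_{j_0}\leq4NB\rho_k$. The same two properties give
$\rho_j\leq\max(\rho_{j_0},\rho_k)$. This proves \eqref{eq:stretch}.

Call $k\geq1$ a \emph{return} if $\sigma_k\not\subset\sigma_{k-1}$. We
next show that
\begin{equation}\label{eq:gain}
\rho_k\leq CL2^{-L}R+K\qquad\text{if $k$ is a return}.
\end{equation}
Take $s\in\sigma_k\setminus\sigma_{k-1}$. This side is free on
$[k,k+2L)$ and is not free at $k+2L$. Applying \eqref{eq:upper} to
$\{-s\}$, we get $m_{k+L}\leq B2^Lm_k$. If $-s$ fails to be free
somewhere in $[k+L,k+2L)$, then \eqref{eq:lower} for $\{+,-\}$ and
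\eqref{eq:lookahead} give
\[
b_k\leq B4^{-L}b_{k+L}+Km_k\leq(B^22^{-L}R+K)m_k.
\]
Otherwise $m$ is affine on $[k+L,k+2L]$, so
$m_{k+2L}\leq(1+BL)m_{k+L}$. Now \eqref{eq:lower} for $\{s\}$ and
\eqref{eq:lookahead} give
\[
b_k\leq B2^{-2L}b_{k+2L}+Km_k\leq\bigl(B^2(1+BL)2^{-L}R+K\bigr)m_k.
\]
This proves \eqref{eq:gain}.

Finally, fix $j\geq0$. Let $k>j$ be the first return after $j$, or an
arbitrarily large index if there is no such return. On $[j,k)$ the sets
$\sigma_l$ decrease, so this interval splits into at most three
intervals on which they are constant. By \eqref{eq:stretch},
$\rho_j\leq C\rho_k+K$. Together with \eqref{eq:gain}, this yields
\[
R\leq CL2^{-L}R+C\rho_\infty+K.
\]
It remains to choose $L$ with $CL2^{-L}\leq1/2$.
\end{proof}

By a \emph{potential} we mean a continuous function $v\geq0$ on $\C$
of the form
\[
v(z)=\mathrm{const}+\int\log|z-t|\,d\nu(t),
\]
where $\nu\neq0$ is a finite positive measure with compact support in
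$\R$. Such a function is symmetric about $\R$, increases with
$|\im z|$, and equals the Poisson integral of its boundary values in
each half-plane. Comparison of Poisson kernels gives, for $r>0$,
\begin{equation}\label{eq:harnack}
\begin{gathered}
v(ir)\leq v(i\lambda r)\leq\lambda v(ir)\quad(\lambda\geq1),\qquad
v(re^{i\theta})\geq\tfrac12|\sin\theta|\,v(ir),\\
v(z)\leq v(\re z+ir)\leq3v(ir)\quad(|z|\leq r).
\end{gathered}
\end{equation}

For every real $n>0$ there is a potential $u_n$, whose measure $\nu_n$
has mass $n$, such that
\begin{equation}\label{eq:equilibrium}
u_n\leq\varphi\ \text{ on }\R,\qquad u_n=\varphi\ \text{ on }\supp\nu_n.
\end{equation}
Indeed, the equilibrium theorem \cite[Theorem~I.1.3]{SaffTotik1997} for
the external field $\varphi/n$ gives a compactly supported $\nu_n$ with
$u_n\leq\varphi$ quasi-everywhere on $\R$ and $u_n\geq\varphi$ on
$\supp\nu_n$. The first inequality holds everywhere, because $\varphi$
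is continuous and the line is thin at none of its points. The
continuity principle for logarithmic potentials then shows that $u_n$
is continuous. The maximum principle off $\supp\nu_n$ gives the
following \emph{domination property}: if $v$ is subharmonic in $\C$,
$v\leq\varphi$ on $\R$, and $v(z)\leq n\log|z|+O(1)$ at infinity, then
$v\leq u_n$. In particular, $u_n$ is nonnegative and increases
with $n$.

\begin{lemma}[Size of the equilibrium potential]\label{lem:size}
There is a constant $B$, depending only on $A$, for which the following
hold.
\begin{enumerate}
\item[(a)] For $c>0$, the sequence $y(c)$ is both lower and upper.
\item[(b)] If $v\geq0$ is subharmonic in $\C$ and $v\leq\varphi$ on
$\R$, then $b_k=\max_{|z|\leq4^k}v(z)$ is a lower sequence.
\item[(c)] The means $m_k$ of $u_n$ over the circles $|z|=4^k$ form an
upper sequence.
\end{enumerate}
Consequently, with $C$ depending only on $A$,
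\begin{equation}\label{eq:size}
C^{-1}y_k(c_n)\leq u_n(i4^k)\leq Cy_k(c_n),\qquad n>0,\quad k\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\sigma\neq\emptyset$, and write $q=q_\sigma=4^\gamma$, where
$\gamma=|\sigma|/2$.

(a) Take $B=16$. Iterating $y_l\leq(y_{l+1}+a_l^\sigma)/q$ gives
\eqref{eq:lower}. A term of \eqref{eq:recursion} that involves a free
side is negative and can be omitted. Hence $y$ is affine where both
sides are free. If the sides outside $\sigma$ are free at $l$, then
inspection of the remaining terms, using $y_{l-1}\geq y_l/4$, gives
\[
y_{l+1}\leq qy_l-\tfrac14\min(a_l^\sigma,y_l).
\]
Iteration gives \eqref{eq:upper}.

(b) Convexity is the three circles theorem. For $k\leq j+1$,
\eqref{eq:lower} holds with $B=4$, so let $k\geq j+2$. Remove from $\C$
the half-lines $s[0,\infty)$, $s\in\sigma$. What remains consists of
one or two angles of opening $\pi/\gamma$. Let $z$ lie in one of them,
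with $|z|=4^j$, and let $\omega$ be harmonic measure at $z$ for the part
of that angle in $|\zeta|<4^{k-1}$. In a half-disc of radius $r$
centered at zero, the arc has harmonic measure at most
$\frac4\pi\arctan(|w|/r)$ at $w$. Using the maps $\zeta^{\pm\gamma}$
and the maximum principle, we obtain
\[
\omega\{|\zeta|\geq4^l\}\leq2q^{j-l}\quad(j\leq l<k),\qquad
\omega\{|\zeta|\leq4^{j-2}\}\leq2q^{-2}\leq\tfrac12.
\]
Bound $v$ by $b_j$ for $|\zeta|\leq4^{j-2}$, by $b_k$ on the arc, and
by \eqref{eq:sampling} on the rest of the boundary. Then
\[
v(z)\leq\tfrac12b_j+A^2a_j^\sigma
+8A\sum_{j<l<k}q^{j-l}a_l^\sigma+8q^{j-k}b_k.
\]
This also holds at the points $s4^j$, $s\in\sigma$. Taking the maximum
over $z$ proves \eqref{eq:lower} with $B=16A^2$.

(c) Write $u=u_n$. By \eqref{eq:harnack},
\begin{equation}\label{eq:means}
\pi^{-1}u(i4^l)\leq m_l\leq3u(i4^l),\qquad
m_l\leq m_{l+1}\leq\max_{|z|\leq4^{l+1}}u(z)\leq38m_l.
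\end{equation}
Let $B\geq38A$. If $s$ is free at $l$, then $u<\varphi$ on
$s[4^l,4^{l+1}]$ by \eqref{eq:sampling}, so this interval misses
$\supp\nu_n$. If both sides are free on $[j,k)$, then $u$ is harmonic
in $4^j<|z|<4^k$, and $m$ is affine on $[j,k]$.

For every side $s$ and every $l$, we claim that
\begin{equation}\label{eq:reallower}
u(sr)\geq C^{-1}\min(a_l^s,m_l),\qquad2\cdot4^l\leq r\leq3\cdot4^l.
\end{equation}
Put $\lambda=a_l^s/A$. On the real diameter of the disc
$|z-sr|<4^l$ we have $\varphi\geq\lambda$. By \eqref{eq:equilibrium},
$u$ is harmonic on the part of the disc where $u<\lambda$, so
$\min(u,\lambda)$ is superharmonic in the disc. On two thirds of its
boundary $|\im z|\geq4^l/2$, and there $u\geq m_l/48$ by
\eqref{eq:harnack} and \eqref{eq:means}. The mean value inequality
proves \eqref{eq:reallower}.

Now suppose that the sides outside $\sigma$ are free on $[j,k)$. For
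$k=j+1$, \eqref{eq:upper} follows from \eqref{eq:means}, so let
$k\geq j+2$. After a reflection we may assume that $+\in\sigma$. With
$h=\log4$, the function $u(e^{t+i\theta})$ is harmonic for $jh<t<kh$,
$0<\theta<\pi/\gamma$. Put
\[
S(t)=\int_0^{\pi/\gamma}u(e^{t+i\theta})\sin\gamma\theta\,d\theta,
\qquad f(t)=u(e^t)+u(e^{t+i\pi/\gamma}).
\]
Two integrations by parts give $S''=\gamma^2S-\gamma f$ on $(jh,kh)$.
To justify them, use a slightly narrower strip with its own sine
function and pass to the limit, by continuity of $u$. Write
$S_l=S(lh)$. By \eqref{eq:harnack}, $S_l$ and $m_l$ are comparable with
absolute constants. For $j<l<k$, the differential equation and
\eqref{eq:reallower} give
\[
\begin{aligned}
G_l&:=(q+q^{-1})S_l-S_{l+1}-S_{l-1}\\
&=\int_{-h}^h\sinh\bigl(\gamma(h-|t|)\bigr)f(lh+t)\,dt
\geq C^{-1}\min(a_l^\sigma,m_l).
\end{aligned}
\]
The numbers $\psi_l=q^l-q^{-l}$ satisfy
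$\psi_{l+1}+\psi_{l-1}=(q+q^{-1})\psi_l$. Therefore
\[
\psi_1S_k+\sum_{j<l<k}\psi_{k-l}G_l
=\psi_{k-j}S_{j+1}-\psi_{k-j-1}S_j\leq Cq^{k-j}m_j.
\]
Since $\psi_l\geq\frac34q^l$ for $l\geq1$, and the term $l=j$ in
\eqref{eq:upper} is at most $m_j$, this proves (c).

To obtain \eqref{eq:size}, take $v=u_n$ in (b). As $k\to\infty$, we
have $b_k\sim m_k\sim nk\log4$ and $y_k(c_n)\sim nk$. Apply
Lemma~\ref{lem:comparison} to the pairs $(b,y(c_n))$ and
$(y(c_n),m)$, and use $m_k/3\leq u_n(i4^k)\leq b_k$.
\end{proof}

We pass from potentials to polynomials by taking the integer part of
a distribution function. This device is classical; see
\cite[Chapter~X]{Koosis1992}.

\begin{lemma}[Discretization]\label{lem:discrete}
Let $v$ be a potential with measure $\nu$. There is a polynomial $P$ of
degree at most $\nu(\R)$ such that, for $r\geq1$ and $x\in\R$,
\begin{gather*}
|P(\pm ir)|\geq\frac{e^{v(ir)}}{2r},\qquad M(r,P)\leq3re^{3v(ir)},\\
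|P(x)|\leq41\bigl(1+v(i)\bigr)(1+x^2)^2\exp\max_{x-1\leq t\leq x+1}v(t).
\end{gather*}
\end{lemma}

\begin{proof}
Put $N(t)=\nu((-\infty,t])$. Let $P$ have its zeros at the jumps of
$\lfloor N\rfloor$, and normalize it by $\log|P(i)|=v(i)$. For
$z\notin\R$, the function $g(t)=\log|(z-t)/(i-t)|$ vanishes at
$\pm\infty$, and integration by parts gives
\[
\log|P(z)|-v(z)=\int_\R\bigl(N(t)-\lfloor N(t)\rfloor\bigr)g'(t)\,dt.
\]
If $t=\tan\alpha$, then $e^{2g(t)}=|z\cos\alpha-\sin\alpha|^2$. This is
a quadratic form in $(\cos\alpha,\sin\alpha)$ whose eigenvalues
$\lambda_1\geq\lambda_2$ have sum $1+|z|^2$ and product $(\im z)^2$.
The positive and negative parts of $g'$ therefore both have integral
$\frac12\log(\lambda_1/\lambda_2)$, and
\[
\bigl|\log|P(z)|-v(z)\bigr|\leq\log\frac{1+|z|^2}{|\im z|}.
\]
This gives the first bound. Since $P$ has only real zeros, $|P(z)|$
increases with $|\im z|$, and \eqref{eq:harnack} gives the second.
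For the third, put $\delta^{-1}=(1+x^2)(1+v(i))$. For $|t-x|\geq1$ we
have $1+t^2\leq3(1+x^2)(t-x)^2$. The Poisson formula then yields
\[
v(x+i\delta)\leq\max_{x-1\leq t\leq x+1}v(t)+3\delta(1+x^2)v(i),
\]
and the last term is at most $3$. Now use $|P(x)|\leq|P(x+i\delta)|$
and $2e^3<41$.
\end{proof}

Every bounded functional on $X$ is given by a finite complex measure
$\mu$ such that $\int|f|\,d|\mu|\leq C_\mu\|f\|_X$. Put
$\widehat\mu(z)=\int(t-z)^{-1}d\mu(t)$. If $\mu$ annihilates the
polynomials, then $P(z)\widehat\mu(z)=\int P(t)(t-z)^{-1}d\mu(t)$ for
each polynomial $P$. Hence
\begin{equation}\label{eq:cauchy}
|P(ir)\widehat\mu(ir)|\leq C_\mu\|P\|_X/|r|,\qquad r\in\R\setminus\{0\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We argue in four steps. Constants $C_1$ may depend on $W$ and $X$.

\medskip
\noindent\textbf{1. An upper bound for polynomials.}
Let $n\geq1$, $\deg P\leq n$ and $\|P/(x-i)\|_X\leq1$. Put
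$G(z)=\int_{z/4}^zP(\zeta)\,d\zeta$. H\"older's inequality and
\eqref{eq:admissible} give
\[
|G(x)|\leq(1+|x|)^2W(x)^A\leq C_1W(x)^{A+1},\qquad x\in\R.
\]
Since $\deg G\leq(A+1)n$, the domination property gives
$|G|\leq C_1e^{(A+1)u_n}$ in $\C$. The coefficient of $z^j$ in $P$ has
modulus at most $\frac43(j+1)$ times that of $z^{j+1}$ in $G$. Cauchy's
inequalities thus give $M(r,P)\leq3M(2r,G)$ for $r\geq1$. By
\eqref{eq:harnack},
\begin{equation}\label{eq:polyupper}
M(r,P)\leq C_1e^{12Au_n(ir)},\qquad r\geq1.
\end{equation}

Suppose that $c_*<\infty$. By \eqref{eq:size},
$u_n(i4^k)\leq Cy_k(c_*)$ for all $n$. Hence polynomials that are
bounded in $X$ form a normal family, and every element of their
closure is an entire function satisfying \eqref{eq:closure}. In
particular, (i) implies (ii).

\medskip
\noindent\textbf{2. Large polynomials.}
For real $n>0$, consider the potential $v(z)=u_n(z/2)/(3A)$. If
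$t$ and $x$ are real and $|t-x|\leq1$, then $v(t)\leq\varphi(x)/3$.
For $|x|\geq2$ this follows from \eqref{eq:admissible}, and for
$|x|\leq2$ we have $v(t)=0$. Lemma~\ref{lem:discrete} and
\eqref{eq:harnack} give a polynomial $P_n$ of degree at most $n$ with
\begin{equation}\label{eq:large}
\begin{gathered}
|P_n(x)|\leq41\bigl(1+u_n(i)\bigr)(1+x^2)^2W(x)^{1/3}\qquad(x\in\R),\\
\frac{e^{u_n(ir)/(6A)}}{2r}\leq|P_n(\pm ir)|\leq M(r,P_n)
\leq3re^{u_n(ir)}\qquad(r\geq1).
\end{gathered}
\end{equation}
In particular, $\|P_n\|_X\leq C_1(1+u_n(i))$.

Suppose that $c_*=\infty$. Then $u_n(i)\to\infty$ by \eqref{eq:size}.
If $\mu$ annihilates the polynomials, \eqref{eq:cauchy} and
\eqref{eq:large} show that $\widehat\mu(ir)=0$ for $|r|\geq1$. Thus
$\widehat\mu$ vanishes off $\R$, and $\mu=0$. By the Hahn--Banach
theorem, (ii) implies (i).

\medskip
\noindent\textbf{3. The rate of approximation.}
The substitution $P=1-(x-i)Q$ shows that the infimum in
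\eqref{eq:rate} equals
\[
\inf\bigl\{\|P/(x-i)\|_X:\deg P\leq n,\ P(i)=1\bigr\}.
\]
By \eqref{eq:polyupper} and \eqref{eq:large}, it lies between
$C_1^{-1}e^{-12Au_n(i)}$ and $C_1e^{-u_n(i)/(7A)}$. Now apply
\eqref{eq:size} with $k=0$.

\medskip
\noindent\textbf{4. The series test.}
Given $\Lambda$, let $\sigma_j=\{s:s4^{k_j}\in\Lambda\}$, so that
$\kappa_j=q_{\sigma_j}-1$. Put $g_j=k_{j+1}-k_j$ and
$w_j=a_{k_j}^{\sigma_j}$, and let $\omega_j$ be the product in
\eqref{eq:omega}. The series in \eqref{eq:series} is
$\sum_j\omega_jw_j$. By \eqref{eq:increments},
\[
y_{k_{j+1}}\geq y_{k_j}+g_jd_{k_j}\geq(1+\kappa_jg_j)y_{k_j}-g_jw_j.
\]
Equivalently,
\begin{equation}\label{eq:telescope}
\omega_{j+1}y_{k_{j+1}}\geq\omega_jy_{k_j}-\beta_j\omega_jw_j,
\qquad\beta_j=\frac{g_j}{1+\kappa_jg_j}\in[\tfrac14,1].
\end{equation}
If the series converges, take its sum as $c$. Since $\omega_1=1$ and
$y_{k_1}\geq c$, \eqref{eq:telescope} gives
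$\omega_jy_{k_j}\geq\sum_{l\geq j}\omega_lw_l$. Thus $y_{k_j}\geq w_j$,
and $w_j/k_j\to\infty$ by \eqref{eq:growth}. Hence $D(c)=\infty$.

Conversely, suppose that $D(c)=\infty$. Let $k_1<k_2<\cdots$ be the
indices $k\geq1$ with $d_k>d_{k-1}$, and let $\sigma_j$ attain the
maximum in \eqref{eq:increments} at $k_j$. For the corresponding set
$\Lambda$, equality holds in \eqref{eq:telescope}. Summation gives
$\sum_j\omega_jw_j\leq4y_{k_1}$. So (ii) and (iii) are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
The necessity of \eqref{eq:closure} was shown in Step~1 above, and
\eqref{eq:critical} shows that it forces zero exponential type. Put
$U=\sup_nu_n$. By \eqref{eq:size} and \eqref{eq:harnack}, $U$ is
finite and satisfies \eqref{eq:harnack}, and $U(i4^k)$ is comparable
to $y_k(c_*)$ for $k\geq0$. Four steps remain. Constants $C_1$ may now
depend on $F$, $\mu$ and $\theta$ as well.

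\medskip
\noindent\textbf{1. Removing a multiplicative constant.}
Let $w$ be subharmonic in $\C$, with $w\leq\varphi$ on $\R$. Suppose
that, for some $K\geq1$ and arbitrarily large $R$, we have
$w\leq KU(iR)$ on $|z|=R$. We claim that $w\leq U$. This plays the role
of the comparison of Poisson integrals with Martin functions in
\cite[Section~1]{BorichevSodin2001}.

Fix $n$, put $\varepsilon=1/(16K)$, and consider the subharmonic
function
\[
v(z)=(1-\varepsilon)u_n(z)+
\varepsilon\bigl(w(z)-KU(iR)\re(z^2/R^2)\bigr).
\]
It is at most $\varphi$ on $\R$, and
\[
v(Re^{i\theta})\leq u_n(Re^{i\theta})+\tfrac18U(iR)\sin^2\theta.
\]
For large $R$ we have $u_n\leq\frac12u_{3n}$ on $|z|=R$. Choose
$N\geq3n$ with $u_N(iR)\geq\frac12U(iR)$. Then \eqref{eq:harnack} gives
$v\leq u_N$ on this circle. The function equal to $\max(v,u_N)$ inside
the circle and to $u_N$ outside is therefore subharmonic. By the
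domination property, $v\leq u_N\leq U$ inside. Since $U(iR)=O(R)$,
letting $R\to\infty$ gives $(1-\varepsilon)u_n+\varepsilon w\leq U$.
Letting $n\to\infty$ proves the claim.

\medskip
\noindent\textbf{2. Estimates on the imaginary axis.}
Let $F\in X$ be entire, and put $F^\flat(z)=z^{-1}\int_0^zF(\zeta)\,d\zeta$.
Monotonicity of $W$, H\"older's inequality and Cauchy's estimate give
\begin{equation}\label{eq:flat}
|F^\flat|\leq C_1W\ \text{ on }\R,\qquad
M(r,F^\flat)\leq M(r,F)\leq2M(2r,F^\flat).
\end{equation}
Assume \eqref{eq:closure}. Then Step~1 gives $|F^\flat|\leq C_1e^U$.
For $|r|\geq2$ and $|z-ir|\leq1$, Harnack's inequality for each $u_n$
gives
\[
U(z)\leq\frac{|r|+1}{|r|-1}\,U(ir)\leq U(ir)+4U(i).
\]
Since $F=(zF^\flat)'$, it follows that
\begin{equation}\label{eq:Faxis}
|F(ir)|\leq C_1|r|e^{U(ir)},\qquad|r|\geq2.
\end{equation}

Let $\mu$ be a functional that annihilates the polynomials, and fix
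$\theta\in(\frac12,1)$. Apply Lemma~\ref{lem:discrete} to
$u_n(\theta z)$. For large $|x|$, the interval $\theta[x-1,x+1]$ lies
between $0$ and $x$. We thus obtain polynomials $Q_n$, uniformly
bounded on the unit disc, with
\[
|Q_n(x)|\leq C_1(1+x^2)^2W(x),\qquad
|Q_n(ir)|\geq\frac{e^{u_n(i\theta r)}}{2|r|}\quad(|r|\geq1).
\]
Write $Q_n=T_n+z^6R_n$ with $\deg T_n\leq5$. The coefficients of $T_n$
are bounded, and $|R_n(x)|\leq C_1W(x)/(1+x^2)$. Hence $T_n$ and $R_n$
are bounded in $X$, and \eqref{eq:cauchy} gives
$|Q_n(ir)\widehat\mu(ir)|\leq C_1|r|^5$ for $|r|\geq1$. Let
$n\to\infty$ and use \eqref{eq:Faxis} to obtain
\begin{equation}\label{eq:product}
|F(i\theta r)\widehat\mu(ir)|\leq C_1|r|^7,\qquad|r|\geq4.
\end{equation}

\medskip
\noindent\textbf{3. Removing the polynomial factor.}
Since $W$ is monotone, the dilations $f(x)\mapsto f(\theta x)$,
$\frac12\leq\theta\leq1$, have norm at most $2$ on $X$. Approximation
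by continuous functions of compact support shows that
$I(\theta)=\int F(\theta t)\,d\mu(t)$ is continuous on $[\frac12,1]$.
We must prove that $I(1)=0$. Suppose not, so that $I(\theta)\neq0$ for
all $\theta$ near $1$.

The function
\[
H_\theta(z)=\int\frac{F(\theta t)-F(\theta z)}{t-z}\,d\mu(t)
\]
is entire and of zero exponential type. Indeed, the integrand is
bounded by $M(|z|+1,F')$ if $|t-z|\leq1$, and by
$|F(\theta t)|+|F(\theta z)|$ otherwise. By dominated convergence,
\[
F(i\theta r)\widehat\mu(ir)=-H_\theta(ir)+\frac{iI(\theta)+o(1)}r,
\qquad|r|\to\infty.
\]
By the Phragm\'en--Lindel\"of principle, a function of zero
exponential type with polynomial growth on a line is a polynomial. So
\eqref{eq:product} shows that, for $\frac12<\theta<1$, $H_\theta$ is a
polynomial of degree at most $7$. Consequently, for every $\theta<1$
near $1$, there is $e(\theta)\in\{-1,0,\ldots,7\}$ such that
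\[
|r|^{-e(\theta)}|F(i\theta r)\widehat\mu(ir)|
\]
has a finite positive limit as $|r|\to\infty$. Choose $\theta<\theta'$
with $e(\theta)=e(\theta')$, and put $\lambda=\theta'/\theta>1$. Then
$|F(i\lambda r)|\leq C_1|F(ir)|$ for large $|r|$. By iteration, $F$ has
polynomial growth on the imaginary axis, so it is a polynomial. This
contradicts $I(1)\neq0$. By the Hahn--Banach theorem, $F$ belongs to
the closure.

\medskip
\noindent\textbf{4. Functions of zero exponential type.}
The limit in \eqref{eq:zerotype} exists because $y_{k+1}\leq4y_k$.
Assume \eqref{eq:zerotype}, and let $F\in X$ have zero exponential
type. By \eqref{eq:flat}, Lemma~\ref{lem:size}(b) applies to
$\log^+(|F^\flat|/C_1)$ and gives a lower sequence $b_k=o(4^k)$. For
$c>c_*$, Lemma~\ref{lem:comparison} yields $b_k\leq Cy_k(c)$, $k\geq0$,
with $C$ independent of $c$. Letting $c\downarrow c_*$ and using
\eqref{eq:flat}, we obtain \eqref{eq:closure}.

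Conversely, suppose that $y_k(c)=o(4^k)$ for some $c>c_*$. For
$N\geq1$, consider the monotone weight with logarithm
$\varphi(x)+4c(|x|-4^N)_+$. Its recursion, started at $c$, agrees with
$y_k(c)$ for $k\leq N$. For $k>N$ the new numbers $a_k^\pm$ are at least
$3c\,4^k$, so the increments of this solution are bounded. By
Lemma~\ref{lem:recursion}, we may apply \eqref{eq:size} and
\eqref{eq:large} to the new weight with $c_n=c$. We get polynomials
$F_N$ such that
\begin{gather*}
|F_N(x)|\leq C(1+c)(1+x^2)^2W(x)^{1/3}\qquad(|x|\leq4^N),\\
C^{-1}y_k(c)-Ck\leq\log M(4^k,F_N)\leq Cy_k(c)+Ck\qquad(1\leq k\leq N),
\end{gather*}
with an absolute constant $C$. A subsequence converges locally
uniformly to an entire function $F$ that satisfies these bounds for all
real $x$ and all $k\geq1$. It belongs to $X$ and has zero exponential
type. By \eqref{eq:critical}, it violates \eqref{eq:closure}.
\end{proof}

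\begin{proof}[Proof of Corollary~\ref{cor:half}]
After a change on a compact set, $W$ is monotone. Then
\eqref{eq:twointegrals} means that
$\sum4^{-k}a_k^+=\sum2^{-k}a_k^-=\infty$. Suppose that $D(c)=\infty$ for
some $c$. By \eqref{eq:recursion},
$y_{k+1}\leq4y_k-\min(a_k^+,2y_k)$, so
$\sum4^{-k}\min(a_k^+,2y_k)<\infty$. Hence $a_k^+>2y_k$ for infinitely
many $k$. At any such index,
\begin{equation}\label{eq:oneside}
y_{k+1}=2y_k-\min(y_{k-1},a_k^-).
\end{equation}
Since $a_{k+1}^+\geq2a_k^+$ for large $k$, the inequality $a_k^+>2y_k$
persists, and \eqref{eq:oneside} holds for all large $k$. It follows
that $\sum2^{-k}\min(y_{k-1},a_k^-)<\infty$.

There are infinitely many $k$ with $d_k>d_{k-1}$, and at the large ones
\eqref{eq:oneside} gives $a_k^-\leq y_k$. Between two consecutive such
indices, $y$ is affine and $a^-$ is convex. Thus
$a_k^-\leq y_k\leq4y_{k-1}$ for all large $k$, and
$\sum2^{-k}a_k^-<\infty$. This contradiction proves density.

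For sharpness, let $0<\alpha<1/2$, and choose an integer $N\geq2$ with
$\delta=1-2\alpha-1/(N-1)>0$. Put $R_j=4^{10N^j}$ and, for $x\geq0$,
\[
\log W(-x)=\sqrt x,\qquad
\log W(x)=\sqrt x+\sum_{j\geq1}R_j\bigl((x/R_j)^\alpha-1\bigr)_+.
\]
This weight is monotone and log-convex, and $x^{-\alpha}\log W(x)$
increases. Each term of the sum contributes $\alpha/(1-\alpha)$ to the
first integral in \eqref{eq:twointegrals}, so both integrals diverge.

Let $\Lambda$ consist of all points $\pm4^k$, $k\geq1$, except the
positive points with $10N^j\leq k<11N^j$ for some $j\geq1$. The product
\eqref{eq:omega} at modulus $4^k$ is $\omega_k=4^{1-k}2^{\ell(k)}$,
where $\ell(k)\leq k/5$ is the number of omitted indices below $k$. The
terms $\sqrt{|x|}$ therefore give a convergent series in
\eqref{eq:series}. The $j$th term of the sum contributes only for
$k\geq e_j:=11N^j$. Since $\omega_{k+1}\leq\omega_k/2$ and
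$\ell(e_j)\leq N^{j+1}/(N-1)$, its contribution is at most
\[
\omega_{e_j}R_j4^{\alpha N^j}\sum_{l\geq0}2^{(2\alpha-1)l}
\leq C_\alpha2^{-\delta N^j}.
\]
These bounds are summable. By Theorem~\ref{thm:main}, the polynomials
are not dense.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moments}]
By condition (iii) of Theorem~\ref{thm:main}, finiteness of $c_*$ is
unchanged when $W$ is replaced by $W^\varepsilon$, $\varepsilon>0$.

Suppose that $c_*=\infty$, and let $\mu\geq0$ satisfy
$\int W^{1/2}d\mu<\infty$. The polynomials are dense in
$C_{W^{1/8}}^0$, and this space maps continuously into
$L^2((1+x^2)\,d\mu)$ with dense range. By a theorem of M.~Riesz
\cite{Riesz1923}, density of the polynomials in $L^2((1+x^2)\,d\mu)$ is
equivalent to determinacy of $\mu$. This applies to $d\mu=dx/W$. It
also applies to the measures in (b). For these, Markov's inequality
bounds the mass of $\pm[x,\infty)$ by $1/W(\pm x)$ for $x>0$. Hence
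$\mu\{W>t\}\leq2/t$ for $t\geq1$, and $\int W^{1/2}d\mu<\infty$.

Suppose that $c_*<\infty$, and let $\varepsilon>0$. The polynomials are
not dense in $L^1(W^{-\varepsilon}dx)$. So there is a real function
$g$, not almost everywhere zero, with $|g|\leq1$ and
$\int x^ngW^{-\varepsilon}dx=0$ for all $n\geq0$. The positive measures
$W^{-\varepsilon}dx$ and $(1+g)W^{-\varepsilon}dx$ have the same
moments. Taking $\varepsilon=1$ completes (a). For (b), take
$\varepsilon=2$. Since $x^n\leq M_n^\pm W(\pm x)$ for $x\geq0$, the
indeterminate measure $\bigl(\int_\R W^{-1}\bigr)^{-1}W^{-2}dx$
satisfies the required bounds.
\end{proof}

\end{document}
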